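\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\GG}{{\mathfrak G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\epsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
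\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\numberwithin{equation}{section}

\title[Uniform bounds for Brauer groups of Kummer surfaces]{Uniform bounds for Brauer groups of Kummer surfaces with quaternionic multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove V\'arilly-Alvarado's uniform boundedness conjecture for the Kummer surfaces of genus $2$ Jacobians over $\Q$ whose geometric endomorphism ring is a maximal order in a quaternion division algebra. Each prime dividing the order of the Brauer group modulo constants either ramifies in that algebra or is below an effective absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Manin, the Brauer group $\Br(X)$ has been the main tool for explaining why rational points on a variety $X$ over a number field $k$ may be missing, or may fail to be dense among the adelic points. Only its quotient by the group $\Br_0(X)$ of constant classes matters for this purpose. For K3 surfaces this quotient is finite by a theorem of Skorobogatov and Zarhin \cite{SZ08}.

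One would like to know how large it can be. Effective bounds were given by Hassett, Kresch and Tschinkel \cite{HKT13} in degree $2$, and by Cantoral Farf\'an, Tang, Tanimoto and Visse \cite{CTTV} for Kummer surfaces of genus $2$ Jacobians. The latter bounds come from isogeny estimates, so they grow with the Faltings height, and the authors ask whether the height is needed. V\'arilly-Alvarado \cite{VA17} conjectures that it is not: the order of $\Br(X)/\Br_0(X)$ should be bounded in terms of $[k:\Q]$ and the lattice $\NS(\ol X)$.

Orr and Skorobogatov \cite{OS18} proved the conjecture for K3 surfaces with complex multiplication, which do not move in families. V\'arilly-Alvarado and Viray \cite{VAV17} related the case of products of isogenous elliptic curves to abelian division fields, and obtained uniform bounds in several situations. Cadoret and Charles \cite{CC20} bounded the $\ell$-primary part, for each fixed prime $\ell$, in one-parameter families. What remains in such a family is to bound the primes that occur, a problem of the same kind as Serre's uniformity question. We solve it for the following geometrically simple abelian surfaces, whose Kummer surfaces have geometric Picard rank $19$.

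\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $c$ with the following property. Let $A$ be a principally polarized abelian surface over $\Q$, for instance the Jacobian of a curve of genus $2$. Suppose that $\End(\ol A)$ is a maximal order in a quaternion algebra of discriminant $D>1$, and let $X=\Kum(A)$. Then
\begin{enumerate}
\item every prime dividing the order of $\Br(X)/\Br_0(X)$ divides $D$ or is at most $c$;
\item the order of $\Br(X)/\Br_0(X)$ is bounded in terms of $D$ alone.
\end{enumerate}
\end{theorem}

Part (2) is V\'arilly-Alvarado's conjecture for these surfaces. Already for $D=6$ they fall into infinitely many isomorphism classes over $\ol\Q$. To our knowledge, a bound at all primes was not known for the rational points of any Shimura family of geometrically simple abelian surfaces with infinitely many such points. Part (1) gives more than the conjecture asks, since $c$ does not depend on the lattice.

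A Brauer class of prime order $p$ gives a rational point on a quotient $Y$ of a Shimura curve with Borel, split Cartan or non-split Cartan level structure at $p$ (Definition~\ref{def:Y}). Theorem~\ref{thm:main} is deduced from the next result.

\begin{theorem}\label{thm:curve}
There is an effectively computable absolute constant $c_0$ such that for all $D>1$ and all primes $p>c_0$ not dividing $D$, every point of $Y(\Q)$ is a CM point.
\end{theorem}

The curve $Y$ has no cusps, so the formal immersions of Mazur and Merel \cite{Maz78, Mer96} and the modular units of Bilu and Parent \cite{BP11} are not available. It can have rational points for every $p$ (Section~\ref{sec:example}), so there is no local obstruction either. As in \cite{BP11}, we compare two bounds for the height $h$ of a rational point $x$ without CM. If $N$ denotes the level, the period theorem of Gaudron and R\'emond gives $h\gg N^{1/2}$. We prove $h\ll N^{1/2-\delta}$ for some $\delta>0$.

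The upper bound is obtained as follows. By the theorem of Kolyvagin and Logachev, the class of $x$ in the Jacobian is killed by an operator that acts on each newform through its central $L$-value. The approximate functional equation writes this operator as a short sum of Hecke operators minus a long sum, both with positive coefficients. Distinct points of $Y$ have almost non-positive N\'eron--Tate pairing, so the long sum has the favourable sign. We dominate the short sum by a positive definite function. It follows that $x$ has very small N\'eron--Tate height, and arithmetic adjunction then bounds $h$. No non-vanishing theorem for $L$-values is used.

Several of these ideas have a history. The inequality for distinct points is a form of Mumford's gap principle \cite{Mum65}. Parent \cite{Par18} combined that principle with a quotient of rank zero to bound the heights of quadratic points on $X_0(p)$ by a power of $p$, and Parent and Yafaev \cite{PY07} used such quotients on Atkin--Lehner quotients of certain Shimura curves. Our positive definite function is a resonator in the sense of \cite{Sou08}.

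The method has limits. It needs the Fricke involution to act non-trivially on $Y$. The principal polarization guarantees this when $D>1$, whereas it fails for the curves $X_{\mathrm{ns}}^+(p)$ of Serre's question. We prove nothing about Picard ranks $17$ and $18$ or about ground fields other than $\Q$, and the bound in part (2) is not effective.

Section~\ref{sec:points} passes from Brauer classes to points on $Y$, and Section~\ref{sec:lower} gives the lower bound for the height. Section~\ref{sec:NT} contains the estimates from Arakelov theory, and Section~\ref{sec:upper} the upper bound. The two theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:example} discusses the case $D=6$.

Implied constants are effective and depend at most on $\eps$, an arbitrarily small positive number whose value may change from line to line. We write $\Gamma=\Gal(\ol\Q/\Q)$.

\section{Brauer classes and rational points on Shimura curves}\label{sec:points}

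\subsection{The curves}
Let $B$ be an indefinite quaternion algebra over $\Q$ of discriminant $D>1$, and let $\OO$ be a maximal order. Let $G$ be the algebraic group $B^\times/\Q^\times$, and put $G_f=\wh B^\times/\wh\Q^\times$. For $g\in G_f$, let $w(g)$ be the product of the primes $q\mid D$ at which $\nrd(g)$ has odd valuation. This is a homomorphism to the positive divisors of $D$, multiplied modulo squares.

Fix a factorization $D=mm'$ with $m,m'>1$. Let $H=\{1,m,m',D\}$, and let $\eta$ be the character of $H$ with
\[
\eta(m)=\eta(m')=-1,\qquad \eta(D)=1.
\]
Fix also a prime $p\geq5$ not dividing $D$, and a non-zero element $t\in\OO/p\cong M_2(\F_p)$ of trace zero.

\begin{defn}\label{def:Y}
We define an order $R\subset\OO$ of reduced discriminant $N$ and a compact open subgroup $U\subset G_f$. The group $U$ consists of the elements $g$ that normalize $\wh\OO$, have $w(g)\in H$, and satisfy the following condition at $p$.
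\begin{itemize}
\item \emph{Cartan case}, $t^2\neq0$. Here $R$ is the preimage of $\F_p[t]$ and $N=Dp^2$. The condition is $g_ptg_p^{-1}=\eta(w(g))t$.
\item \emph{Borel case}, $t^2=0$. Here $R$ is the Eichler order preserving $\ker t$ and $N=Dp$. The condition is that $g_p$ lies in the image of $R_p^\times$.
\end{itemize}
We let $Y$ be the Shimura curve of level $U$ over $\Q$.
\end{defn}

The image $U_0$ of $\wh R^\times$ is normal in $U$, and $U/U_0\cong H$. Since $\nrd(\wh R^\times)=\wh\Z^\times$, the curve $Y$ is geometrically connected. Thus $Y(\C)=\Delta\backslash\mathcal H$, where $\mathcal H$ is the upper half plane and $\Delta=G(\Q)^+\cap U$.

The dual of $\wh R$ under the reduced trace is $\omega^{-1}\wh R$, where $\omega\in\wh B^\times$ normalizes $\wh R$ and $\nrd(\omega)\wh\Z=N\wh\Z$. Indeed, at $q\mid D$ we take a uniformizer of $\OO_q$. At $p$ we take the usual Atkin--Lehner matrix in the Borel case. In the Cartan case we take $pj$, where $j\in\OO_p^\times$ anticommutes with a trace zero lift of $t$. We call $\omega$ the \emph{Fricke element}. It does not lie in $U$, and
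\begin{equation}\label{eq:Uplus}
\langle U,\omega\rangle/U_0=H\times\langle\omega_p\rangle\cong(\Z/2)^3 .
\end{equation}

A point $x\in Y(\ol\Q)$ determines an abelian surface $A_x$ admitting an action of $\OO$. Analytically, $A_x=B_\R/\OO$, with the complex structure given by right multiplication by some $J\in B_\R$ with $J^2=-1$. We put
\[
h(x)=\max(1,h_F(A_x)),
\]
where $h_F$ is the stable Faltings height. If $x$ is not a CM point, then $A_x$ is simple, and $\NS(A_x)\otimes\Q$ consists of the alternating forms
\[
E_\mu(a,b)=\trd(\mu a\bar b),\qquad \mu\in B,\quad \trd\mu=0 .
\]
One of $\pm E_\mu$ is a positive Riemann form exactly when $\nrd\mu>0$. On an order of reduced discriminant $N$, the Pfaffian of $E_\mu$ has absolute value $N|\nrd\mu|$.

\subsection{The point attached to a Brauer class}
The description of the Galois action on $\OO$ in the next proof is due to Dieulefait and Rotger \cite{DR04}.

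\begin{prop}\label{prop:point}
Let $A$ be as in Theorem~\ref{thm:main}, and let $p\geq5$ be a prime not dividing $D$ such that $\Br(\ol A)[p]^\Gamma\neq0$. Then, for some choice of $m$ and $t$, the curve $Y$ has a rational point that is not a CM point.
\end{prop}

\begin{proof}
The left $\OO$-module $\HH_1(A(\C),\Z)$ is free, and we identify it with $\OO$. An element $\sigma\in\Gamma$ acts on $\End(\ol A)=\OO$ as conjugation by some $n_\sigma\in B^\times$, which normalizes $\OO$ and has finite order modulo $\Q^\times$. Hence $\sigma$ acts on the Tate module $\wh\OO$ by
\[
b\longmapsto n_\sigma b\,g_\sigma,\qquad g_\sigma\in n_\sigma^{-1}\wh\OO^\times .
\]
The principal polarization is $E_\mu$ with $\nrd\mu=1/D$. Let $\chi$ be the cyclotomic character. The Galois equivariance of the Weil pairing says that
\[
n_\sigma^{-1}\mu n_\sigma=e_\sigma\mu,\qquad e_\sigma=\chi(\sigma)/\nrd(n_\sigma g_\sigma),
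\]
and taking norms gives $e_\sigma=\pm1$.

If $e_\sigma=1$, then $n_\sigma$ lies in $\Q(\mu)\cong\Q(\sqrt{-D})$, and $n_\sigma/\bar n_\sigma$ is a root of unity. As $D\geq6$, the element $n_\sigma$ is proportional to $1$ or to $\mu$, so $w(g_\sigma)\in\{1,D\}$. If $e_\sigma=-1$, then $n_\sigma$ anticommutes with $\mu$. After scaling, $n_\sigma^2=m$ is a squarefree integer, and $B=(-D,m)_\Q$. This integer divides $D$ because $n_\sigma$ normalizes $\OO$, and it is positive because $B$ is indefinite. It is neither $1$ nor $D$ because $B$ is a division algebra. By the first case, the pair $\{m,D/m\}$ does not depend on $\sigma$. If $e_\sigma=1$ for all $\sigma$, choose $m$ arbitrarily. In all cases
\[
w(g_\sigma)\in H\quad\text{and}\quad \eta(w(g_\sigma))=e_\sigma .
\]

The group $\HH^2(\ol A,\mu_p)$ consists of the $\mu_p$-valued alternating forms on $\OO/p$. It is the direct sum of two Galois stable subspaces of dimension $3$. One is $\NS(\ol A)/p$, made of the forms $\trd(\mu a\bar b)$. The other is made of the forms $\trd(t\bar ab)$ with $\trd t=0$, and it is isomorphic to $\Br(\ol A)[p]$ by the Kummer sequence. The form attached to $t$ is invariant if and only if $g_\sigma tg_\sigma^{-1}=e_\sigma t$ for all $\sigma$. For such a non-zero $t$, every $g_\sigma$ lies in $U$.

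Finally, consider $A$ with its $B$-action and the chosen trivialization of its Tate module. The quasi-isogeny $n_\sigma^{-1}$ identifies the $\sigma$-conjugate of this triple with its translate by $g_\sigma$. The triple therefore defines a point of $Y(\Q)$, which is not CM because $\End(\ol A)=\OO$.
\end{proof}

\section{A lower bound for the Faltings height}\label{sec:lower}

We use the period theorem of Masser and W\"ustholz in the sharp form of Gaudron and R\'emond.

\begin{theorem}[{\cite[Thm.~1.2]{GR14}}]\label{thm:period}
Let $(A,L)$ be a geometrically simple polarized abelian surface over a number field $k\subset\C$, and let $\gamma$ be a non-zero period. Then
\[
(\deg_LA)^{1/2}\ll[k:\Q]\,\|\gamma\|_L^2\,\max(1,h_F(A),\log\deg_LA).
\]
\end{theorem}

\begin{prop}\label{prop:lower}
If $x\in Y(\Q)$ is not a CM point, then $h(x)\gg N^{1/2}$.
\end{prop}

\begin{proof}
Write $A_x=B_\R/\OO$, and let $A'=B_\R/R$ with the same complex structure $J$. This surface is a quotient of $A_x$ by a subgroup of $A_x[p]$ determined by the $U_0$-level structure. Lifting $x$ to level $U_0$ and adding a full level $3$ structure, we see that $A'$ has a model over a field of bounded degree. After a further extension of bounded degree, all its polarizations are defined over that field. Moreover $h_F(A')\leq h(x)+\log p$.

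On the trace zero part of $B_\R$, the form $\nrd$ is positive on $\R J$ and negative definite on $J^\perp$. Changing its sign on $J^\perp$ gives a Euclidean norm with $\|b\|^2\geq|\nrd b|$. The trace zero elements of $\OO$ form a lattice of covolume $O(D)$, and its non-zero vectors have length at least $1$, since $B$ is a division algebra. By Minkowski's second theorem its covering radius is $O(D)$. Approximating a large constant multiple of $DJ$, we find $\mu\in\OO$ of trace zero with
\[
\nrd\mu\asymp D^2,\qquad|\trd(\mu J)|\asymp D .
\]
Up to sign, $E_\mu$ is a polarization of $A'$ of degree $2N\nrd\mu\asymp ND^2$. The period $1\in R$ has squared norm $|\trd(\mu J)|\asymp D$. Theorem~\ref{thm:period} gives $N^{1/2}\ll h(x)+\log N$, and the claim follows.
\end{proof}

\section{Estimates for the N\'eron--Tate pairing}\label{sec:NT}

Let $\xi\in\Pic(Y)\otimes\Q$ be the Hodge class, that is, the orbifold canonical class scaled to have degree one. For $x,y\in Y(\ol\Q)$ we write $\pair xy$ for the N\'eron--Tate pairing of $x-\xi$ and $y-\xi$, and $|x|^2=\pair xx$. We extend this notation linearly to divisors. This section proves the following.

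\begin{prop}\label{prop:NT}
Let $x,y\in Y(\ol\Q)$, and let $N$ be large.
\begin{enumerate}
\item If $x\neq y$, then $\pair xy\leq O(N^{\eps-1})\,(h(x)+h(y))$.
\item If $x$ is not a CM point, then $h(x)\ll|x|^2+N^{1/4+\eps}|x|+N^\eps$.
\end{enumerate}
\end{prop}

\subsection{A Galois cover and its reduction}
Let $r$ be the least odd prime not dividing $N$, so that $r\ll\log N$. Let $Z=\Delta(pr)\backslash\mathcal H$ be a geometric component of the fine moduli curve with full level $pr$ structure. It is a Galois cover of $Y_{\ol\Q}$ with group $\GG=\Delta/\Delta(pr)$. Put $V_Z=2g(Z)-2$. The volume formula for Shimura curves gives
\begin{equation}\label{eq:volume}
V_Z/|\GG|\asymp \varphi(D)N/D\gg N^{1-\eps},\qquad\log V_Z\ll\log N .
\end{equation}

We recall the stable reduction of $Z$ above a prime $q$. In the reduction graph, a node $uu'=\pi$ has length $-\log|\pi|$, where $|q|=1/q$.

\smallskip
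(R1) If $q\nmid Dpr$, the reduction is good. The stabilizer in $\GG$ of a point of the special fibre has bounded order. Indeed, a subgroup of index at most $4$ comes from $\OO$-linear automorphisms of the corresponding abelian surface. These are units of an imaginary quadratic order or of a definite quaternion order over $\Z$.

\smallskip
(R2) If $q\mid D$, the \v Cerednik--Drinfeld theorem \cite{BC91} shows that the graph is $(q+1)$-regular, with $V_Z/(q-1)$ vertices of genus zero and with edges of length $\log q$. The eigenvalues of its adjacency matrix other than $\pm(q+1)$ come from cusp forms of weight two, so they have absolute value at most $2\sqrt q$. Stabilizers of vertices and edges in $\GG$ are finite subgroups of $B'^\times/\Q^\times$ for a definite quaternion algebra $B'$ over $\Q$, so they have bounded order.

\smallskip
(R3) Let $q\in\{p,r\}$. The model given by Drinfeld level structures is regular over an unramified extension of $\Z_q[\zeta_q]$. Its special fibre consists of $q+1$ Igusa curves, which cross with distinct tangents at each of the $s=V_Z/(2q(q+1))$ supersingular points; see \cite[Ch.~13]{KM85}, and \cite{Buz97} for the passage to Shimura curves. Blow up these points, make a tame base change of degree $q+1$, and normalize. The result is semistable (compare \cite{EP21}). Its graph is complete bipartite, with $q+1$ Igusa vertices, $s$ supersingular vertices of genus $q(q-1)/2$, and edges of length $l=\log q/(q^2-1)$. Apply the argument of (R1) to the curve with the level at $q$ removed. It shows that the stabilizer in $\GG$ of a closed point of the original special fibre is an extension of a group of bounded order by a subgroup of $\SL_2(\F_q)$. For $q=p$ this subgroup lies in a Cartan or Borel subgroup. So the stabilizer has order $O(rq^2)$, and its $q$-subgroups have order $O(q)$.

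\subsection{Local heights}
We use the intersection theory of \cite{Zha93}, with the measures given by the relative dualizing sheaf and the hyperbolic metric. Work over a number field $k$ over which $Z$ has split semistable reduction, and over which $\GG$ and all points under discussion are defined. The symbol $\sum_v$ denotes the sum over the places of $k$ with weights $[k_v:\Q_v]/[k:\Q]$.

Let $\Omega$ be the relative dualizing sheaf of the minimal regular model, with the hyperbolic metric, and let $h_\Omega$ be its height function. Then
\begin{equation}\label{eq:Omega}
h_\Omega(z)=h(z)+O(\log N),\qquad \Omega^2=O(V_Z\log N).
\end{equation}
For the pullback $\mathcal L$ of the dualizing sheaf of the moduli stack of level one, these estimates follow from the Kodaira--Spencer map \cite{YuaKS} and from the formula for $\mathcal L^2$ in \cite{KRY06, YuaMH}. The former compares $\mathcal L$ with the Faltings line bundle up to a factor dividing $D$. The latter gives $\mathcal L^2/\deg\mathcal L=O(\log D)$. The difference $\Omega-\mathcal L$ is a vertical divisor above $pr$. Along an Igusa component above $q$ it equals the divisor of $q$, because the level structure extracts a $q$th root of the Serre--Tate parameter. Comparing degrees then shows that along a supersingular component it is $q/(q+1)$ times that divisor. Both bundles are relatively nef, so \eqref{eq:Omega} follows.

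For each place $v$ we define a function $\lambda_v=i_v+j_v$ on pairs of distinct points of $Z$.

If $v$ is finite, $i_v$ is the intersection number of the two sections. Thus $i_v(z,z')=-\log|u(z)-u(z')|_v$ if $z$ and $z'$ lie in one residue disc with parameter $u$, and it is zero otherwise. The term $j_v$ is the Green function of the reduction graph for the probability measure that gives each component the mass $\deg(\Omega|_{\text{component}})/V_Z$. It is normalized to have mean zero for that measure.

If $v$ is infinite, let $K_\tau$ be the heat kernel of the hyperbolic surface $Z_v(\C)$, and let $d$ be the distance. For a small absolute constant $\rho>0$, put
\[
\lambda_v(z,z')=2\pi\int_0^\infty\Bigl(K_\tau(z,z')-\frac1{2\pi V_Z}\Bigr)d\tau,\qquad i_v(z,z')=\log^+\frac{\rho}{d(z,z')} .
\]
In both cases $j_v$ extends to the diagonal.

The Faltings--Hriljac formula and adjunction give, for $z\neq z'$,
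\begin{align}
\pair z{z'}_Z&=a(z)+a(z')-\sum_v\lambda_v(z,z'),\label{eq:FH}\\
\pair zz_Z&=2a(z)+h_\Omega(z)-\sum_vj_v(z,z)+O(1).\label{eq:adj}
\end{align}
Here the pairing on $Z$ is taken with respect to the canonical class divided by $V_Z$, and
\[
a(z)=\frac{h_\Omega(z)}{V_Z}-\frac{\Omega^2}{2V_Z^2}=\frac{h(z)+O(\log N)}{V_Z}.
\]
If $z,z'$ lie over $x,y\in Y$, the projection formula gives
\begin{equation}\label{eq:proj}
\pair xy=\sum_{g\in\GG}\pair z{gz'}_Z .
\end{equation}

For $e\in Z$ let $n_e$ be the order of its stabilizer in $\GG$. The Riemann--Hurwitz formula gives $\sum_e(n_e-1)\ll V_Z$.

\begin{lemma}\label{lem:local}
There are numbers $c_v\geq0$ with $\sum_vc_v\ll N^\eps$ such that
\begin{enumerate}
\item[(a)] $\lambda_v(z,z')\geq-c_v/V_Z$ for $z\neq z'$;
\item[(b)] $\sum_{g\in\GG}|j_v(z,gz')|\leq c_v$ for all $z,z'$;
\item[(c)] $\sum_{g\neq1}i_v(z,gz)\leq\sum_e(n_e-1)\lambda_v(z,e)+c_v$ whenever $n_z=1$.
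\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Infinite places.} An element $\gamma$ normalizing $\OO$ has $\trd(\gamma)^2/\nrd(\gamma)\in\Z$. So elliptic elements of $\Delta$ have order at most $6$, and hyperbolic elements have translation length bounded below. By the Margulis lemma we can choose $\rho$ so that the elements moving a given point by less than $2\rho$ lie in a finite cyclic group. Any unit ball therefore contains a bounded number of points of any $\Delta$-orbit, counted with multiplicity.

The usual bounds for the heat kernel of $\mathcal H$ now give
\[
\sum_{g\in\GG}\Bigl|2\pi\int_0^1K_\tau(z,gz')\,d\tau-i_v(z,gz')\Bigr|\ll1,\qquad \sum_{g\in\GG}K_1(z,gz')\ll1.
\]
By the maximum principle, the second bound holds for $K_\tau$ for all $\tau\geq1$. Selberg's eigenvalue bound, transferred by the Jacquet--Langlands correspondence, gives
\[
\Bigl|K_\tau-\frac1{2\pi V_Z}\Bigr|\ll e^{-3\tau/16}\qquad(\tau\geq1).
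\]
Cut the integral defining $\lambda_v$ at $\tau=6\log V_Z$. The tail is $O(1/V_Z)$. Since $K_\tau\geq0$, we get (a), and the bounds above give (b), with $c_v\ll\log N$.

The elements $g$ with $i_v(z,gz)>0$ are rotations about a single point $e$, through angles of at least $\pi/3$. Each satisfies $i_v(z,gz)\leq i_v(z,e)+O(1)$. Applying (b) to this $e$ and (a) to all the others gives (c).

\emph{Finite places: (a) and (b).} We prove $j_v\geq-c_v/V_Z$, which implies (a) since $i_v\geq0$. In case (R1) we have $j_v=0$.

In case (R2), let $n$ be the number of vertices, and let $P_\tau$ be the transition kernel of the continuous time random walk with jump rate one. For vertices $\alpha,\beta$,
\[
j_v(\alpha,\beta)=\frac{\log q}{q+1}\int_0^\infty\Bigl(P_\tau(\alpha,\beta)-\frac1n\Bigr)d\tau .
\]
The spectral gap is at least $1-2\sqrt2/3$. Also $P_\tau\geq0$, and $\sum_gP_\tau(\alpha,g\beta)\ll1$ because stabilizers are bounded. Cutting the integral at a constant multiple of $\log V_Z$ gives both estimates at vertices, with $c_v\ll\log q\log N$. On edges, $j_v$ is the bilinear interpolation of its values at vertices, plus a term in $[0,\log q]$ when the two points lie on the same edge. Edge stabilizers are bounded, so the estimates persist.

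In case (R3), consider first the potential $j_v(\alpha,\cdot)$ of an Igusa vertex $\alpha$. By symmetry the $s$ edges at any Igusa vertex carry equal currents, whose sum has absolute value at most $1$. Hence $j_v(\alpha,\cdot)=O(l/s)$. For an arbitrary point $\alpha$ of the graph, symmetry of $j_v$ shows that $j_v(\alpha,\cdot)$ is $O(l/s)$ at the Igusa vertices. On the star of a supersingular vertex it solves a Dirichlet problem with these boundary values, with a sink of mass at most $1/s$ at the centre, and with a unit source at $\alpha$ if $\alpha$ lies in that star. So $j_v(\alpha,\beta)$ is $O(l/s)$, plus a term in $[0,l]$ when $\alpha$ and $\beta$ lie in the same open star. Now $l/s\ll\log q/V_Z$, and the stabilizer of a star has order $O(rq^2)$. Both estimates follow with $c_v\ll r\log q$.

\emph{Finite places: (c).} Only the stabilizer $S$ of the residue disc of $z$ contributes. Let $u$ be a parameter on this disc. For $1\neq g\in S$, Weierstrass preparation gives
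\[
g^*u-u=b_g\cdot(\text{unit})\cdot\prod_e(u-u(e)),
\]
where $b_g$ is an integral constant and $e$ runs over the fixed points of $g$ in the disc. Hence
\[
\sum_{g\neq1}i_v(z,gz)=\sum_e(n_e-1)i_v(z,e)-\sum_{1\neq g\in S}\log|b_g|_v .
\]
By the lower bound for $j_v$, we may replace $i_v(z,e)$ by $\lambda_v(z,e)$ at a cost of $O(c_v)$.

Suppose $|b_g|_v<1$. A power of $g$ of prime order $\ell$ acts on integral power series as $1+\partial$, with $0<\|\partial\|\leq|b_g|_v$. Expanding $(1+\partial)^\ell=1$ gives $|\ell|_v\leq\|\partial\|^{\ell-1}$. So $\ell=q$ and $-\log|b_g|_v\leq\log q/(q-1)$. In particular these $g$, together with $1$, form a $q$-group. In case (R3) it has order $O(q)$, so it contributes $O(\log q)$. In the other cases $S$ has bounded order, so the contribution is bounded, and it vanishes once $q$ exceeds an absolute constant.
\end{proof}

\subsection{Elliptic points}

\begin{lemma}\label{lem:elliptic}
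The sum of $h(y)$ over the elliptic points $y$ of $Y$ is $O(N^{1/2+\eps})$.
\end{lemma}

\begin{proof}
Let $Y_0$ be the quotient by $H$ of the Shimura curve of level one. Its elliptic points have CM by one of boundedly many orders, with discriminants $d$ dividing $12D$ and conductor at most $2$. By Eichler's count of optimal embeddings, each order accounts for at most $O(D^\eps)$ times its class number of points. The corresponding surfaces are isogenous, with bounded degree, to products of elliptic curves with CM by the maximal order. By the Chowla--Selberg formula their height is
\[
O\bigl(\log|d|+|L'(1,\chi_d)|/L(1,\chi_d)\bigr).
\]
The class number formula and the bound $L'(1,\chi_d)\ll\log^2|d|$ show that the sum of the heights of the elliptic points of $Y_0$ is $O(D^{1/2+\eps})$.

Let $\gamma$ be an elliptic element. It is not scalar modulo $p$. In the Borel case the sheets of $Y\to Y_0$ are indexed by $\mathbb P^1(\F_p)$, and $\gamma$ fixes at most two of them. In the Cartan case they are indexed by the conjugates $t'$ of $t$, and $\gamma$ acts by $t'\mapsto\eta(w(\gamma))\gamma t'\gamma^{-1}$. This linear map is not the identity on trace zero matrices, so it fixes at most $2p$ points of the quadric $t'^2=t^2$. In both cases each elliptic point of $Y_0$ lies under $O((N/D)^{1/2})$ elliptic points of $Y$.
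\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:NT}]
By \eqref{eq:FH} and Lemma~\ref{lem:local}(a), for $z\neq z'$ we have
\begin{equation}\label{eq:mumford}
\pair z{z'}_Z\leq\frac{h(z)+h(z')+O(N^\eps)}{V_Z}.
\end{equation}
Together with \eqref{eq:proj} and \eqref{eq:volume}, this proves (1).

For (2), let $E=\sum_y(1-1/n_y)\,y$, where $y$ runs over the elliptic points of $Y$ and $n_y\leq 6$ is the order of $y$. Its pullback to $Z$ is $\sum_e(n_e-1)e$. In the expression \eqref{eq:proj} for $\pair yy$, at most six terms are diagonal. We bound these by \eqref{eq:adj} and Lemma~\ref{lem:local}(b), and the others by \eqref{eq:mumford}. This gives $|y|^2\ll N^\eps h(y)$. By (1) and Lemma~\ref{lem:elliptic},
\[
|E|^2\ll N^\eps\sum_yh(y)+N^{\eps-1}\Bigl(\sum_yh(y)\Bigr)^2\ll N^{1/2+\eps}.
\]

Now let $z$ lie over $x$. As $x$ is not a CM point, $n_z=1$. Formulas \eqref{eq:Omega}--\eqref{eq:proj} and Lemma~\ref{lem:local}(b),(c) give
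\begin{align*}
|x|^2&=h_\Omega(z)+2|\GG|a(z)-\sum_v\Bigl(\sum_{g}j_v(z,gz)+\sum_{g\neq1}i_v(z,gz)\Bigr)+O(1)\\
&\geq h(x)-\sum_e(n_e-1)\sum_v\lambda_v(z,e)-O(N^\eps)\\
&=h(x)+\pair xE-\sum_e(n_e-1)\bigl(a(z)+a(e)\bigr)-O(N^\eps).
\end{align*}
The last sum is $O(N^{\eps-1/2}h(x))$ by \eqref{eq:volume} and Lemma~\ref{lem:elliptic}. It remains to use $|\pair xE|\leq|x|\,|E|$.
\end{proof}

\section{An upper bound for the Faltings height}\label{sec:upper}

In this section $p$ exceeds a suitable absolute constant, and $x\in Y(\Q)$ is not a CM point.

\begin{prop}\label{prop:upper}
There is an absolute constant $\delta>0$ such that
\[
|x|^2\ll N^{\eps-\delta}h(x)\qquad\text{and}\qquad h(x)\ll N^{1/2-\delta+\eps}.
\]
\end{prop}

For $g\in G_f$, let $n(g)$ be the least positive integer $n$ such that $g$ has a representative $b\in\wh R$ with $\nrd(b)\wh\Z=n\wh\Z$. This function is submultiplicative and is a product of local factors $n_q$. It is invariant under inversion and under conjugation by $U$ and $\omega$.

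For $q\nmid N$ we have $n_q=q^k$ on the sphere of radius $k$ in the Bruhat--Tits tree. At $p$, there are $O((k+1)p^k)$ cosets $bR_p^\times$ in $R_p$ whose norm has valuation $k$. Indeed, each has measure $\asymp p^{-2k}$ in $R_p$. The norm form is the orthogonal sum of a unimodular binary form and another form, so it vanishes modulo $p^k$ on a set of measure $O((k+1)p^{-k})$. It follows that
\begin{equation}\label{eq:count}
\#\{g\in G_f/U_0:n(g)=n\}\ll n^{1+\eps}.
\end{equation}

A $U$-biinvariant function $\phi$ on $G_f$ that is summable on $G_f/U$ defines a Hecke operator $T_\phi=\sum_{g\in G_f/U}\phi(g)[g]$ on $\Jac(Y)(\Q)\otimes\R$. Let $\kappa(g)$ be the average of $\pair xy$ over the image $y$ of $x$ under the correspondence $UgU$. Hecke correspondences multiply $\xi$ by their degree, and their operator norm is at most their degree. Therefore
\[
\pair x{T_\phi x}=\sum_{g\in G_f/U}\phi(g)\kappa(g),\qquad|\kappa(g)|\leq\kappa(1)=|x|^2 .
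\]
If $g\notin U$, each such $y$ differs from $x$, because $x$ is not CM. The surface $A_y$ is isogenous to $A_x$ with degree $n(g)^2$. So Proposition~\ref{prop:NT}(1) gives the one-sided bound
\begin{equation}\label{eq:kappa}
\kappa(g)\leq O(N^{\eps-1})\bigl(h(x)+\log n(g)\bigr)\qquad(g\notin U).
\end{equation}

\subsection{An operator that kills rational points}
For $M>0$ put
\[
a_M(n)=\sum_{k\geq1}\frac{e^{-2\pi k^2n/M}}{k^2n},\quad
F^+(g)=\sum_{u\in U/U_0}a_M(n(gu)),\quad F^-(g)=\sum_{u\in U/U_0}a_{N/M}(n(gu\omega)).
\]
The functions $F^\pm$ are non-negative and $U$-biinvariant. Let $F=F^+-F^-$.

\begin{lemma}\label{lem:kill}
For every $M>0$ we have $\sum_{g\in G_f/U}F(g)\kappa(g)=0$.
\end{lemma}

\begin{proof}
Let $\pi$ be a cuspidal representation of $G$ of weight two, and let $f$ be the newform attached to it by the Jacquet--Langlands correspondence. On $\pi_{\mathrm{fin}}^{U_0}$, let $T_n$ be the sum of $\pi(b)$ over the cosets $b\wh R^\times\subset\wh R$ with $\nrd(b)\wh\Z=n\wh\Z$. The series $\sum T_nn^{-s}$ is the Godement--Jacquet zeta integral of the characteristic function of $\wh R$. By \cite{GJ72} it is $L(f,s)$ times a matrix of Dirichlet polynomials.

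The Fourier transform of that characteristic function is $N^{-1}$ times the characteristic function of $\omega^{-1}\wh R$. The archimedean root number is $-1$. The signs by which the local functional equations for $B$ and for $M_2(\Q)$ differ cancel, since $D$ has an even number of prime factors. So the completed series $\Lambda(s)=(2\pi)^{-s}\mathit{\Gamma}(s)\sum T_nn^{-s}$ satisfies
\[
\Lambda(s)=-N^{1-s}\,\pi(\omega)\,\Lambda(2-s).
\]
Splitting the Mellin integral at $1/M$ in the usual way, we find that the value of $\sum T_nn^{-s}$ at $s=1$ is
\[
\sum_n\frac{T_n}ne^{-2\pi n/M}-\pi(\omega)\sum_n\frac{T_n}ne^{-2\pi nM/N}.
\]
On $\pi_{\mathrm{fin}}^U$ this operator is $T_F$. Thus $T_F$ vanishes on $\pi_{\mathrm{fin}}^U$ whenever $L(f,1)=0$.

By the Eichler--Shimura relation and Faltings' theorem, $\Jac(Y)$ is isogenous over $\Q$ to a product of the modular abelian varieties $A_f$. The Hecke module $\Jac(Y)(\Q)\otimes\C$ is a sum of modules $\pi_{\mathrm{fin}}^U$, and such a module can occur only if $A_f(\Q)$ is infinite. By the theorem of Kolyvagin--Logachev and Kato \cite{KL89, Kat04}, this forces $L(f,1)=0$. Hence $T_F$ kills $x-\xi$.
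\end{proof}

\subsection{A positive definite majorant}
Let $\KK$ be the compact group generated by $U$, $\omega_p$ and the groups $G(\Q_q)$ for $q\mid D$. Then $[\KK:U]\ll N^\eps$. Put $\nu(g)=\min_{k\in\KK}n(gk)$. This function is $\KK$-biinvariant, symmetric and submultiplicative, and it is a product of local factors $\nu_q$. It equals $1$ exactly on $\KK$.

\begin{lemma}\label{lem:majorant}
There is an absolute constant $b\geq3$ such that for all large $M$ there is a $\KK$-biinvariant function $\Psi\colon G_f\to[0,1]$ with these properties:
\begin{enumerate}
\item $\Psi(1)=1$, and $\Psi(g)=0$ if $\nu(g)>M^{2b}$;
\item $\Psi(g)\geq5/(4\nu(g))$ if $1<\nu(g)\leq M^2$;
\item $\sum_{g\in G_f/U}\Psi(g)\kappa(g)\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi(g)=1/\nu(g)$ if $\nu(g)\leq M^b$ and all prime factors of $\nu(g)$ are at most $M^2$. Let $\psi(g)=0$ otherwise. Define
\[
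\Psi(g)=\sum_{y\in G_f/\KK}\psi(y)\psi(g^{-1}y)\Big/\sum_{y\in G_f/\KK}\psi(y)^2 .
\]
Then $0\leq\Psi\leq1$, and (1) holds. The operator $T_\Psi$ is a positive multiple of the square of the self-adjoint operator $T_\psi$, which gives (3).

For (2), let $\sigma_q=\sum_y\nu_q(y)^{-2}$, summed over the local cosets at $q$. Then $\sigma_q=(q^2+1)/(q^2-q)$ for $q\nmid N$, while $\sigma_p=1+O(1/p)$ and $\sigma_q=1$ for $q\mid D$. In particular $\sigma_q\leq1.3$ for $q\geq5$. The denominator of $\Psi$ is at most $\prod_{q\leq M^2}\sigma_q$. We bound the numerator from below by keeping only some of the cosets $y=(y_q)$.

At a prime $q\geq5$ dividing $\nu(g)$ we keep $y_q=1$ and $y_q=g_q$. They contribute $2/\nu_q(g)$. At a prime $q\leq3$ dividing $\nu(g)$, consider the segment from $1$ to $g_q$ in the tree. We keep the $q^k$ vertices at distance $k$ beyond each of its ends, for $0\leq k\leq5$. They contribute $2(1+q^{-1}+\dots+q^{-5})/\nu_q(g)$. In each case the contribution is at least $\frac32\sigma_q/\nu_q(g)$.

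At the remaining primes $q\leq M^2$ the weight is $\nu_q(y_q)^{-2}$. For the product of the probability measures $\nu_q^{-2}/\sigma_q$, the mean of $\sum_q\log\nu_q(y_q)$ is
\[
\ll\sum_{q\leq M^2}\frac{\log q}q\ll\log M.
\]
By Markov's inequality, if $b$ is large enough, the cosets with $\prod_q\nu_q(y_q)\leq M^{b-3}$ have measure at least $5/6$. We keep these.

For every coset kept, $\nu(y)$ and $\nu(g^{-1}y)$ are at most $6^5M^2M^{b-3}\leq M^b$. Hence $\Psi(g)\geq\frac56\cdot\frac32/\nu(g)$.
\end{proof}

From now on we take $\delta=1/(5b+1)$ and $M=N^\delta$.

\begin{lemma}\label{lem:dominate}
We have $F(1)\asymp1$, and $F(g)\leq0.9\,F(1)\Psi(g)$ for all $g\notin U$ with $\nu(g)\leq M^2$.
\end{lemma}

\begin{proof}
Let $\theta$ be the character of the group \eqref{eq:Uplus} that is trivial on $U$ and has $\theta(\omega)=-1$. It exists because $\omega\notin U$. In both cases $\theta(\omega_p)=-1$. The restriction of $\theta$ to $H$ is $\eta$ in the Cartan case and is trivial in the Borel case. Put
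\[
F_\infty(g)=\zeta(2)\sum_{u}\frac{\theta(u)}{n(gu)},
\]
where $u$ runs over \eqref{eq:Uplus}. Uniformly in $n$ we have $0\leq\zeta(2)/n-a_M(n)\ll M^{-1/2}$. Therefore
\begin{equation}\label{eq:compare}
F(g)\leq F_\infty(g)+O\bigl((M/N)^{1/2}\bigr),\qquad F(1)=F_\infty(1)+O(M^{-1/2}).
\end{equation}

The function $F_\infty$ factors. Write $w(g)=dd'$ with $d\mid m$ and $d'\mid m'$. Then
\[
F_\infty(g)=\zeta(2)\,f_m(d)\,f_{m'}(d')\Bigl(\frac1{n_p(g)}-\frac1{n_p(g\omega_p)}\Bigr)\prod_{q\nmid N}\frac1{n_q(g)},
\qquad f_m(d)=\frac1d\mp\frac dm,
\]
with the minus sign in the Cartan case. We have $f_m(1)f_{m'}(1)\geq1/3$, so $F_\infty(1)\asymp1$ and $F(1)\asymp1$. If $d\in\{1,m\}$, then $|f_m(d)|=f_m(1)$. Otherwise $d$ and $e=m/d$ are distinct integers at least $2$, and
\[
\frac{|f_m(d)|}{f_m(1)}=\frac{|e\mp d|}{de\mp1}\leq\frac57 .
\]

Let $g\notin U$. Suppose first that $\nu(g)=1$, so $\Psi(g)=1$. If $w(g)\notin H$, then $F_\infty(g)\leq\frac57F_\infty(1)$. If $w(g)\in H$, then $g\in U\omega$, and $F_\infty(g)<0$. Suppose next that $1<\nu(g)\leq M^2$. Then
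\[
F_\infty(g)\leq\frac{F_\infty(1)}{(1-1/p)\nu(g)}\leq\frac{4}{5(1-1/p)}F_\infty(1)\Psi(g).
\]
In all cases $F_\infty(g)\leq0.85\,F_\infty(1)\Psi(g)$. Since $\Psi(g)\geq M^{-2}$ and $(M/N)^{1/2}=o(M^{-2})$, the lemma follows from \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By Lemmas~\ref{lem:kill} and~\ref{lem:majorant}(3), the function $\Phi=F-0.9F(1)\Psi$ satisfies $\sum_g\Phi(g)\kappa(g)\leq0$. Separating the identity coset gives
\[
0.1\,F(1)\,|x|^2\leq-\sum_{g\notin U}\Phi(g)\kappa(g),
\]
where all sums are over $G_f/U$. Let $F^{\mathrm{tail}}$ be the restriction of $F^+$ to the set $\nu(g)>M^2$. By Lemma~\ref{lem:dominate}, outside $U$ we can write
\[
-\Phi=\Xi-F^{\mathrm{tail}},\qquad 0\leq\Xi\leq F^-+F(1)\Psi .
\]
By \eqref{eq:count}, $\sum_gF^{\mathrm{tail}}(g)\ll e^{-M}$. Since $|\kappa|\leq|x|^2$, this term can be absorbed in the left-hand side.

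Because $\Xi\geq0$, the one-sided bound \eqref{eq:kappa} applies to what remains. Using \eqref{eq:count} again, and the fact that $n\leq N$ on $\KK$, we have
\[
\sum_gF^-(g)\log(2n(g))\ll N^{1+\eps}/M,\qquad\sum_g\Psi(g)\log(2n(g))\ll N^\eps M^{5b}.
\]
Both right-hand sides equal $N^{1-\delta+\eps}$. Hence $|x|^2\ll N^{\eps-\delta}h(x)$.

Inserting this in Proposition~\ref{prop:NT}(2) gives
\[
h(x)\ll N^{\eps-\delta}h(x)+N^{1/4-\delta/2+\eps}h(x)^{1/2}+N^\eps ,
\]
and so $h(x)\ll N^{1/2-\delta+\eps}$.
\end{proof}

\section{Uniform bounds for the Brauer group}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Suppose that $p$ exceeds the absolute constant of Section~\ref{sec:upper}, and that $x\in Y(\Q)$ is not a CM point. Propositions~\ref{prop:lower} and~\ref{prop:upper}, with $\eps=\delta/2$, give
\[
N^{1/2}\ll h(x)\ll N^{1/2-\delta/2}.
\]
So $N$, and with it $p$, is bounded by an effective absolute constant.
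\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Br_1(X)$ be the kernel of $\Br(X)\to\Br(\ol X)$. The quotient $\Br_1(X)/\Br_0(X)$ is $\HH^1(\Gamma,\Pic\ol X)$. Since $\Gamma$ acts through a finite subgroup of $\GL_{19}(\Z)$, its order is bounded by an effective absolute constant. By \cite[Prop.~1.3]{SZ12} there is an injection
\[
\Br(X)/\Br_1(X)\hookrightarrow\Br(\ol X)^\Gamma\cong\Br(\ol A)^\Gamma .
\]
Proposition~\ref{prop:point} and Theorem~\ref{thm:curve} show that the last group has no $p$-torsion if $p>c_0$ and $p\nmid D$. This proves (1).

For (2), it remains to bound the $\ell$-primary part of $\Br(\ol A)^\Gamma$ for each of the finitely many other primes $\ell$. This is the result of Cadoret and Charles \cite{CC20}, whose argument we recall. Over a field of bounded degree, $A$ is a fibre of the universal abelian surface over the Shimura curve of discriminant $D$ with full level $3$ structure. By \cite{CT13}, outside a finite set of points of bounded degree, the $\ell$-adic Galois image of a fibre has bounded index in that of the generic fibre. A compact $\ell$-adic Lie group has only finitely many open subgroups of a given index. So, including the exceptional points, only finitely many Galois images occur. Each of them has a finite group of invariants in $\Br(\ol A)[\ell^\infty]$, by \cite{SZ08}.
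\end{proof}

\section{An example}\label{sec:example}

Let $D=6$, so that $H=\{1,2,3,6\}$. The quotient by $H$ of the Shimura curve of level one is the projective line. Infinitely many of its rational points come from genus $2$ curves over $\Q$; see \cite{BG08, LSSV24} for equations. Their Jacobians have unbounded Faltings height, so the estimates of \cite{CTTV} are unbounded along this family. Theorem~\ref{thm:main} gives a single bound for all of them.

CM points cannot be left out of Theorem~\ref{thm:curve}. Write $B=\Q\langle i,j\rangle$ with $i^2=-1$, $j^2=3$ and $ij=-ji$, and let $\OO$ be generated by $i$, $j$ and $(1+i+j+ij)/2$. For $p\geq5$ let $t$ be the class of $i$. The corresponding Cartan subgroup is non-split when $p\equiv3\pmod4$.

Let $x$ be the point of $Y$ given by the fixed point of $i$ in $\mathcal H$. Since $\Z[i]$ has class number one, Shimura's reciprocity law shows that $\Gal(\ol\Q/\Q(i))$ acts on the level structure of $x$ through $\wh{\Z[i]}^\times$, whose image lies in $U_0$. Complex conjugation acts through $j$. This element lies in $U$, because $w(j)=3$ and $jtj^{-1}=-t$. Hence $x\in Y(\Q)$ for every $p\geq5$.

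\begin{thebibliography}{LSSV24}

\bibitem[BG08]{BG08} S. Baba and H. Granath, \emph{Genus 2 curves with quaternionic multiplication}, Canad. J. Math. \textbf{60} (2008).

\bibitem[BP11]{BP11} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. \textbf{173} (2011).

\bibitem[BC91]{BC91} J.-F. Boutot and H. Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura: les th\'eor\`emes de \v Cerednik et de Drinfeld}, Ast\'erisque \textbf{196--197} (1991).

\bibitem[Buz97]{Buz97} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. \textbf{87} (1997).

\bibitem[CC20]{CC20} A. Cadoret and F. Charles, \emph{A remark on uniform boundedness for Brauer groups}, Algebr. Geom. \textbf{7} (2020).

\bibitem[CT13]{CT13} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013).

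\bibitem[CTTV]{CTTV} V. Cantoral Farf\'an, Y. Tang, S. Tanimoto and E. Visse, \emph{Effective bounds for Brauer groups of Kummer surfaces over number fields}, J. Lond. Math. Soc. \textbf{97} (2018).

\bibitem[EP21]{EP21} B. Edixhoven and P. Parent, \emph{Semistable reduction of modular curves associated with maximal subgroups in prime level}, Doc. Math. \textbf{26} (2021).

\bibitem[GR14]{GR14} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem[GJ72]{GJ72} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. \textbf{260}, Springer, 1972.

\bibitem[HKT13]{HKT13} B. Hassett, A. Kresch and Yu. Tschinkel, \emph{Effective computation of Picard groups and Brauer--Manin obstructions of degree two K3 surfaces over number fields}, Rend. Circ. Mat. Palermo \textbf{62} (2013).

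\bibitem[Kat04]{Kat04} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KM85]{KM85} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies \textbf{108}, Princeton, 1985.

\bibitem[KL89]{KL89} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Algebra i Analiz \textbf{1} (1989).

\bibitem[KRY06]{KRY06} S. Kudla, M. Rapoport and T. Yang, \emph{Modular forms and special cycles on Shimura curves}, Ann. of Math. Studies \textbf{161}, Princeton, 2006.

\bibitem[LSSV24]{LSSV24} J. Laga, C. Schembri, A. Shnidman and J. Voight, \emph{Rational torsion points on abelian surfaces with quaternionic multiplication}, Forum Math. Sigma \textbf{12} (2024).

\bibitem[Maz78]{Maz78} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978).

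\bibitem[Mer96]{Mer96} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996).

\bibitem[Mum65]{Mum65} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965).

\bibitem[OS18]{OS18} M. Orr and A. Skorobogatov, \emph{Finiteness theorems for K3 surfaces and abelian varieties of CM type}, Compos. Math. \textbf{154} (2018).

\bibitem[Par18]{Par18} P. Parent, \emph{Heights on squares of modular curves}, with an appendix by P. Autissier, Algebra Number Theory \textbf{12} (2018).

\bibitem[PY07]{PY07} P. Parent and A. Yafaev, \emph{Proving the triviality of rational points on Atkin--Lehner quotients of Shimura curves}, Math. Ann. \textbf{339} (2007).

\bibitem[SZ08]{SZ08} A. Skorobogatov and Yu. Zarhin, \emph{A finiteness theorem for the Brauer group of abelian varieties and K3 surfaces}, J. Algebraic Geom. \textbf{17} (2008).

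\bibitem[SZ12]{SZ12} A. Skorobogatov and Yu. Zarhin, \emph{The Brauer group of Kummer surfaces and torsion of elliptic curves}, J. Reine Angew. Math. \textbf{666} (2012).

\bibitem[Sou08]{Sou08} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008).

\bibitem[VA17]{VA17} A. V\'arilly-Alvarado, \emph{Arithmetic of K3 surfaces}, in Geometry over nonclosed fields, Simons Symposia, Springer, 2017.

\bibitem[VAV17]{VAV17} A. V\'arilly-Alvarado and B. Viray, \emph{Abelian $n$-division fields of elliptic curves and Brauer groups of product Kummer and abelian surfaces}, Forum Math. Sigma \textbf{5} (2017).

\bibitem[Yua22a]{YuaKS} X. Yuan, \emph{Explicit Kodaira--Spencer map over Shimura curves}, arXiv preprint, 2022.

\bibitem[Yua22b]{YuaMH} X. Yuan, \emph{Modular heights of quaternionic Shimura curves}, arXiv preprint, 2022.

\bibitem[Zha93]{Zha93} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. \textbf{112} (1993).

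\end{thebibliography}

\end{document}
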